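\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\hv}{\hat v}
\newcommand{\Ri}{R_\infty}
\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{dfno}{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{A Szpiro inequality for Drinfeld modules\\ and Anderson motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the analogue of Szpiro's conjecture for Drinfeld modules of generic characteristic over global function fields: the height is bounded linearly by the conductor of the Tate modules, the genus and the degree of the base field. The rank, the coefficient ring and the reduction types are arbitrary.

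The same inequality holds for all semisimple Anderson motives of bounded rank and weight. An effective Shafarevich theorem follows.

The proof is a descent by Cartier operators. These divide heights by $q$, with an error that we bound by the ramification of the Tate modules.
\end{abstract}

\section*{Introduction}

Let $K$ be a global function field and let $\varphi$ be a Drinfeld $A$-module of generic characteristic over $K$. We ask whether the ramification of its Tate modules controls the size of its coefficients. For elliptic curves over number fields the expected answer is Szpiro's conjecture, which Lockhart, Rosen and Silverman extended to abelian varieties \cite{LRS}.

For Drinfeld modules it is not enough to count places of bad reduction. The modules $\varphi_t=\theta+a\tau+\tau^2$ with $a\in\Fq[\theta]$ have good reduction at all finite places, and their heights are unbounded. One has to measure wild ramification, at the infinite places too. Mornev \cite{M} showed that at a finite place a sufficiently deep ramification subgroup acts trivially, although the image of wild inertia can be infinite. He used this to define a local conductor, and bounded it from \emph{above} by the volume of the period lattice. Our subject is the \emph{lower} bound.

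Fix a suitable element $t\in A$ and let $\theta$ be its image in $K$ (see \S\ref{setting}). Let $k$ be the field of constants of $K$, let $g$ be the genus, $d=[K:k(\theta)]$, and let $\iota$ be the inseparable degree of $K/\Fq(\theta)$. The \emph{height} $h$ of a finite family in $K$ is the degree of the least effective divisor that bounds the poles of all its members. The height of a polynomial, or of a family of matrices of polynomials, is that of the family of all coefficients.

\begin{dfno}
For a place $v$ of $K$ consider the Tate modules at all primes $\ell$ of $\Fq[t]$ other than the residual characteristic of $v$. No prime is excluded if $v$ is infinite. Let $u_v$ be the infimum of the numbers $u\ge0$ for which the upper ramification subgroup $I_v^u$ acts trivially on these modules. Put $\ff_v=0$ if the inertia group $I_v$ acts trivially, and $\ff_v=1+u_v$ otherwise. The \emph{conductor} is $\ff=\sum_v\ff_v\deg v$.
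\end{dfno}

Where Mornev's conductor is defined it equals $u_v$; by Mornev and Pink \cite{MP} the choice of primes is immaterial there.

\begin{ithm}\label{A}
Every Drinfeld $A$-module $\varphi$ of rank $r$ and generic characteristic over $K$ is $K$-isomorphic to a Drinfeld module $\varphi'$ with
\[ h(\varphi'_t)\le c\,(\ff(\varphi)+g+d). \]
The constant $c$ is effective and depends only on $A,t,r,\iota$.
\end{ithm}

The closest earlier results are those of Asayama and Huang \cite{AH} and Huang \cite{H}. They treat rank $2$ and $A=\Fq[t]$, assuming that at each place the $j$-invariant is either small or has valuation prime to $p$. Under this assumption they compute the local conductors and obtain a Szpiro inequality, with explicit constants and no tame term, by adding up local formulas. They suggest that a similar inequality holds in higher rank. In general there is no local inequality to add up: replacing a period lattice $\Lambda$ by $a\Lambda$ keeps the conductor and makes the local height arbitrarily large. Theorem~\ref{A} is a global statement. For the modules $\theta+a\tau+\tau^2$ above it forces $u_\infty$ to grow linearly with $\deg a$.

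We deduce it from the analogue of the conjecture for abelian varieties. The terminology is recalled in \S\ref{motives}.

\begin{ithm}\label{B}
Let $M$ be a semisimple $A$-motive of generic characteristic over $K$, of rank $r$ and weight at most $w$. Then $M$ has a $K[t]$-basis in which the matrix $\Phi$ of $\tau$ satisfies
\[ \deg_t\Phi\le c,\qquad h(\Phi)\le c\,(\ff(M)+g+d). \]
The same bounds hold for the matrices of a fixed basis of $A$ over $\Fq[t]$. One can take for $c$ an effective polynomial in $r,w,\iota$ whose coefficients depend only on $A$ and $t$.
\end{ithm}

For the motive of an abelian Anderson module the weight is at most the dimension. Linear growth in $\ff(M)$ is the correct order, since $\ff(M)=O(h(\Phi))$ in every basis (Theorem~\ref{upper}). Some dependence on $\iota$ is unavoidable, as it is for elliptic curves over function fields \cite{PS}.

\begin{ithm}\label{C}
Up to isomorphism there are at most $|k|^{c(N+g+d)}$ motives as in Theorem~\ref{B} with $\ff(M)\le N$, for a constant $c$ of the same kind. They all occur in an effectively computable finite list.
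\end{ithm}

This is an effective Shafarevich theorem. As the conductor is an isogeny invariant, it contains the finiteness of isogeny classes of Drinfeld modules over $K$ in generic characteristic, due to Taguchi \cite{T}.

\medskip
Here is the plan of the proof. Up to a twist, the inverse of $\tau$ is given by $q$ Cartier operators. Anderson \cite{A2} used the contracting property of such operators to compute $L$-functions, and we borrow this idea. We measure vectors by canonical valuations, defined by Tate's limit as are the local heights of Poonen \cite{P}. Their unit balls are the local form of Gardeyn's maximal models \cite{G}. In \S\ref{local} we show that a Cartier operator divides these valuations by $q$, with an error bounded by the ramification.

Start with generators of $M$ of size $H$. After $n$ steps we have vectors of size about $H/q^n$, but their degree in $t$ has grown to $O(n)$ and they need not generate $M$. In \S\ref{small} we repair both defects at the cost of a factor $O(n^2)$. The least possible $H$ thus satisfies $H\le cn^2(1+H/q^n)$ for all $n\ge1$, and so is bounded.

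\section{Preliminaries concerning motives}

\subsection{The setting}\label{setting}

Let $F$ be a global function field of characteristic $p$ with field of constants $\Fq$. Let $\infty$ be a place of $F$ and $A$ the ring of functions regular elsewhere. Fix $t\in A$ which is not a $p$-th power, and a basis $z_1,\dots,z_s$ of $A$ over $\Fq[t]$.

Let $K/\Fq$ be a global function field with an injective $\Fq$-algebra homomorphism $\gamma\colon A\to K$, and put $\theta=\gamma(t)$. We keep the notation $k,g,d,\iota$. Degrees of places are taken over $k$. Each place $v$ is normalized by $v(K^\times)=\Z$ and is extended to $K(t)$ as the Gauss valuation. The valuation of a matrix is the minimum over its entries. We write $\sigma$ for the endomorphisms of $A\otimes K$ and $K(t)$ that fix $A$, respectively $t$, and raise the elements of $K$ to the $q$-th power.

\subsection{Motives}\label{motives}

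An \emph{$A$-motive} \cite{A1} is a finitely generated projective $A\otimes K$-module $M$ with a $\sigma$-linear map $\tau\colon M\to M$ such that $M/K\tau(M)$ is killed by a power of the ideal $(a\otimes1-1\otimes\gamma(a):a\in A)$. If $M$ has rank $r\ge1$ then it is free over $K[t]$ of rank $\rho=rs$. In a basis, $\tau$ acts on row vectors by $\xi\mapsto\sigma(\xi)\Phi$, and
\[ \det\Phi\in K^\times(t-\theta)^e \]
for an integer $e\ge0$, the \emph{dimension}. Put $V=M\otimes_{K[t]}K(t)$. The motive is \emph{semisimple} if $V$ is a direct sum of minimal nonzero subspaces stable under $\tau$ and $A$.

Let $\Ri\subset K(t)$ be the ring of functions of degree $\le0$. A \emph{lattice} is a finitely generated $\Ri$-submodule $L$ that spans $V$. The matrix $\Phi_L$ of $\tau$ in a basis of $L$ has determinant of degree $e$. For an integer $w\ge1$ we say that $M$ has \emph{weight at most $w$} if $\tau L\subset t^wL$ for some lattice. In this case $e\le\rho w$.

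Gluing $M$ to $L$ gives a vector bundle $\cM$ on $\mathbf P^1_K$. We put
\[ W_b=H^0(\cM(b))=M\cap t^bL,\qquad b\in\Z. \]

\begin{ex}\label{drin}
The motive of a Drinfeld module $\varphi$ is $M=K[\tau]$, with $a\in A$ acting by right multiplication by $\varphi_a$. The degree in $\tau$ extends to $V$ by the rule $\deg_\tau\sum_{i<\rho}P_i\tau^i=\max(\rho\deg P_i+i)$. The vectors of degree $\le n$ form a lattice $\Lambda_n$, and $t\Lambda_n=\Lambda_{n+\rho}$. Any $\rho$ vectors of degrees $n-\rho+1,\dots,n$ are a basis of $\Lambda_n$. Hence $M$ has weight at most $1$. It is simple, since $m,\tau m,\dots,\tau^{\rho-1}m$ span $V$ for every nonzero $m\in M$.
\end{ex}

\begin{ex}
The motive of an abelian Anderson module is finitely generated over $K[\tau]$. Let a finite set $U$ generate it over both $K[t]$ and $K[\tau]$. For large $n$ the lattice $L=\sum_{j\le n}\Ri\tau^jU$ contains $tU$, so $L\subset\Ri\tau L$ by Nakayama's lemma. Thus $\Phi_L^{-1}$ has entries in $\Ri$, and the weight is at most $e$.
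\end{ex}

\subsection{Tate modules}

For a nonconstant monic $f\in\Fq[t]$ put $T_f=(M/fM\otimes_KK^{\rm sep})^\tau$. By Lang's theorem this is a free $\Fq[t]/f$-module of rank $\rho$, and
\[ T_f\otimes_{\Fq}K^{\rm sep}=M/fM\otimes_KK^{\rm sep}. \]
The Tate module at $\ell$ is $\varprojlim T_{\ell^n}$. For a Drinfeld module $T_f$ is the $\Fq$-dual of $\varphi[f]$.

Call $f$ \emph{admissible at $v$} if $v(f(\theta))\le0$. The invariants $u_v$ and $\ff_v$ of $M$ are those of the introduction, formed with the modules $T_f$ for all $f$ admissible at $v$.

\section{The canonical valuation}\label{local}

Fix a motive $M$, a $K[t]$-basis of $M$, and a place $v$ with uniformizer $\pi$.

\subsection{Construction}

Put $\lambda_v=\max\{0,-v(\Phi),-v(\Phi^{-1})\}$. This integer is zero for almost all $v$. Let $v_0(m)$ be the valuation of the coordinate vector of $m\in V$. For $m\ne0$ we have $|v_0(\tau m)-qv_0(m)|\le\lambda_v$. So the limit
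\[ \hv(m)=\lim_{j\to\infty}q^{-j}v_0(\tau^jm) \]
exists, is independent of the basis, and satisfies $|\hv-v_0|\le\lambda_v$. We put $\hv(0)=\infty$. The function $\hv$ is ultrametric, and for $P\in K(t)$ and $a\in A$ we have
\begin{gather*}
\hv(Pm)=v(P)+\hv(m),\qquad \hv(\tau m)=q\hv(m),\qquad \hv(am)\ge\hv(m),\\
\hv(m_1\wedge\dots\wedge m_\rho)\ge\textstyle\sum\hv(m_i).
\end{gather*}
The last formula refers to the $\Fq[t]$-motive $\bigwedge^\rho_{K[t]}M$. Each relation holds for $v_0$ up to a bounded error, which disappears in the limit.

\subsection{Comparison with Tate modules}

Let $f$ be admissible at $v$, and let $E_f/K_v$ be the finite Galois extension cut out by $T_f$. For $m\in M/fM\otimes E_f$ write $m=\sum y_l\xi_l$ with $y_l\in E_f$, where $(\xi_l)$ is an $\Fq$-basis of $T_f$. Put
\[ \hv_f(m)=\min_l v(y_l). \]
We give $E_f[t]/f$ the Gauss valuation of the remainder modulo $f$. Let $v_{0,f}(m)$ be the resulting valuation of the coordinate vector of $m$ in our basis of $M$.

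\begin{lem}\label{approx}
\textup{(1)} We have $|\hv_f-v_{0,f}|\le\lambda_v$ on nonzero vectors.

\textup{(2)} For nonzero $m\in M$ we have $\hv_f(m)\to\hv(m)$ as $\deg f\to\infty$.

\textup{(3)} If $\ff_v=0$ then $\hv$ is integer-valued on $M\setminus\{0\}$ and on $(\bigwedge^\rho M)\setminus\{0\}$.
\end{lem}
\begin{proof}
Reduction modulo $f$ does not decrease the valuation of a polynomial. The inverse of $t-\theta$ modulo $f$ has valuation at least $-v(t-\theta)$. Indeed, if $v(\theta)\ge0$ then $f(\theta)$ is a unit, and if $v(\theta)<0$ then $1-t/\theta$ is a unit of $\cO_{K_v}[t]/f$. So the reductions of $\Phi$ and $\Phi^{-1}$ have valuation $\ge-\lambda_v$, and $|v_{0,f}(\tau m)-qv_{0,f}(m)|\le\lambda_v$. Now $\hv_f-v_{0,f}$ is bounded and $\hv_f\circ\tau=q\hv_f$. Hence $\hv_f$ is the Tate limit of $v_{0,f}$, which gives (1).

Fix $j$. For large $\deg f$ we have $v_{0,f}(\tau^jm)=v_0(\tau^jm)$, and therefore $|\hv_f(m)-\hv(m)|\le2\lambda_vq^{-j}$. This proves (2).

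If $\ff_v=0$ then each $E_f$ is unramified, so $\hv_f$ is integer-valued and (2) applies. The same goes for $\bigwedge^\rho M$, whose modules $T_f$ are the determinants of those of $M$.
\end{proof}

\subsection{The main local estimate}

Let $x\in K$ be an element which is not a $p$-th power. Put $n_v=v(dx/x)+1\ge0$.

\begin{thm}\label{orth}
If $m=\sum_{i=0}^{q-1}x^i\tau(m_i)$ with $m_i\in M$, then for each $i$
\[ \hv(x^i\tau m_i)\ge\hv(m)-(q-1)(u_v+n_v). \]
\end{thm}
\begin{proof}
By Lemma~\ref{approx}(2) it suffices to prove this for $\hv_f$. Taking coordinates in a basis of $T_f$, we are reduced to the following claim about $E=E_f$: if $y=\sum_{i<q}x^iy_i^q$ with $y_i\in E$, then $v(x^iy_i^q)\ge v(y)-(q-1)(u_v+n_v)$.

Let $\varpi$ be a uniformizer of $E$, let $\varepsilon$ be the ramification index and $G$ the Galois group. The different is generated by $d\pi/d\varpi$. By \cite[IV, \S1, Prop.~4]{S}, rewritten in the upper numbering, its valuation is
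\[ 1-\frac1\varepsilon+\int_0^\infty\Bigl(1-\frac1{|G^u|}\Bigr)du\ \le\ 1-\frac1\varepsilon+u_v. \]
Hence $dx/x=\alpha\,d\varpi/\varpi$ with $v(\alpha)\le u_v+n_v$. The operator $\varpi\,d/d\varpi$ does not decrease valuations. So $\partial=x\,d/dx$ decreases them by at most $u_v+n_v$.

If $y=\sum_{i<p}x^iy_i^p$ then $x^iy_i^p=(1-(\partial-i)^{p-1})y$. This proves the claim with $p$ in place of $q$. To pass from a power $p^j$ to $p^{j+1}$, decompose each $y_i$ once more. The total loss is $u_v+n_v$ times $(p^j-1)+p^j(p-1)=p^{j+1}-1$.
\end{proof}

\subsection{An upper bound on the conductor}

The next result shows that $\ff(M)$ is finite. Finiteness of $u_v$ at finite places is proved in \cite{M} for Drinfeld modules, and a monodromy theorem for motives is announced there. We use Fontaine's method, in the following form \cite[Prop.~1.5]{F}. Let $E/K_v$ be finite Galois and let $\mu>0$. Suppose that $E$ embeds in every finite extension $K'/K_v$ that admits an $\cO_{K_v}$-algebra homomorphism $\cO_E\to\cO_{K'}/\{v\ge\mu\}$. Then all upper ramification breaks of $E/K_v$ are at most $\mu$.

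\begin{thm}\label{upper}
We have $\ff_v\le(q+3)\lambda_v$ and $\ff(M)\le2\rho(q+3)\,h(\Phi)$.
\end{thm}
\begin{proof}
Write $\lambda=\lambda_v$ and let $f$ be admissible. If $\lambda=0$ then the equation $\sigma(\xi)\Phi=\xi$ modulo $f$ defines a finite \'etale $\cO_{K_v}$-scheme, so $\ff_v=0$.

In general let $\Psi$ be the matrix whose rows are a basis of $T_f$ over $\Fq[t]/f$. By Lemma~\ref{approx}(1) the matrices $X=\pi^\lambda\Psi$ and $Y=\pi^\lambda\Psi^{-1}$ are integral. They satisfy
\[ XY=\pi^{2\lambda},\qquad \sigma(X)\,\pi^\lambda\Phi=\pi^{q\lambda}X. \]
Take $\mu>(q+2)\lambda$ and a homomorphism $\cO_{E_f}\to\cO_{K'}/\{v\ge\mu\}$. Lift the images of $X,Y$ to matrices $X',Y'$ over $\cO_{K'}[t]/f$. By the first relation $\Psi'=\pi^{-\lambda}X'$ is invertible and $v(\Psi'^{-1})\ge-\lambda$. By the second, $Z=\sigma(\Psi')\Phi\Psi'^{-1}$ satisfies $v(Z-1)\ge\mu-(q+2)\lambda>0$. The product $\Omega=\cdots\sigma^2(Z)\sigma(Z)Z$ converges, and $\sigma(\Omega\Psi')\Phi=\Omega\Psi'$. Thus $T_f$ has a basis defined over $K'$, and $E_f$ embeds in $K'$. We get $u_v\le(q+2)\lambda$, and the first bound follows.

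Put $h_v=\max\{0,-v(\Phi)\}$. Cramer's rule gives $\lambda_v\le2\rho h_v+v(\det\Phi)$. Since $\det\Phi$ is a nonzero polynomial, $\sum_vv(\det\Phi)\deg v\le0$. Summation gives the second bound.
\end{proof}

\section{Small vectors}\label{small}

\subsection{The size filtration}

Write $\theta=x^\iota$, where $x\in K$ is not a $p$-th power, and put $n_v=v(dx/x)+1$. Let $\Sigma$ be the set of places at which $\ff_v$, $v(x)$ or $v(dx/x)$ is nonzero. Define a divisor $D=\sum D_v\,v$ by
\[ D_v=\lceil u_v\rceil+n_v+|v(\theta)|\quad(v\in\Sigma),\qquad D_v=0\quad(v\notin\Sigma), \]
and put $\delta=\deg D$. We have $D_v\ge1$ on $\Sigma$, because $n_v=0$ implies $v(x)\ne0$. The poles of $dx/x$ are simple and lie among the zeros and poles of $x$. Hence $\deg\Sigma\le\ff(M)+2g+4d$. Also $\sum_{v\in\Sigma}n_v\deg v=2g-2+\deg\Sigma$. Therefore
\begin{equation}\label{delta}
\max\{g,\deg\Sigma\}\le\delta\le2\ff(M)+4g+6d.
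\end{equation}

For a real number $a$ put
\begin{align*}
M(a)&=\{m\in M:\hv(m)\ge-aD_v\text{ for all }v\},\\
R(a)&=\{P\in K[t]:v(P)\ge-aD_v\text{ for all }v\}.
\end{align*}
For a $K$-subspace $W\subset M$ put $W(a)=W\cap M(a)$. The set $M(a)$ is an $A\otimes k$-module, $R(a)M(a')\subset M(a+a')$, and $\tau M(a)\subset M(qa)$. By Riemann--Roch every vector has a $K^\times$-multiple in some $M(a)$.

We have $M(-1)=0$. Indeed, for $m\in M(-1)$ each coefficient $y$ of a coordinate of $\tau^jm$ satisfies $v(y)\ge q^jD_v-\lambda_v$ for all $v$. So these coefficients vanish for large $j$, and $m=0$.

\begin{lem}\label{siegel}
Let $a\ge0$ be an integer. Let $W,W'\subset M$ be finite-dimensional $K$-subspaces spanned by $W(a)$ and $W'(a)$. Put $N=\dim W+\dim W'$ and $a'=N(a+2)$. Then $W\cap W'$ is spanned by $(W\cap W')(a')$.
\end{lem}
\begin{proof}
Let $U\subset M$ be any finite-dimensional $K$-subspace. Its vectors with $\hv\ge0$ form a lattice over the local ring of $v$. So $\dim_kU(j)/U(j-1)\le\delta\dim U$ for each integer $j$. As $U(-1)=0$ we get
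\[ \dim_kU(a')\le(a'+1)\,\delta\dim U. \]
On the other hand, Riemann--Roch for $(a'-a)D$ and the inequality $g\le\delta$ give
\[ \dim_kW(a')+\dim_kW'(a')\ge N(a'-a-1)\,\delta. \]
Let $U$ be the span of $(W\cap W')(a')$. The left side is at most $\dim_kU(a')+\dim_k(W+W')(a')$. If $U\ne W\cap W'$ we obtain $N(a'-a-1)\le(N-1)(a'+1)$, that is, $a'\le N(a+2)-1$. This is a contradiction.
\end{proof}

\begin{lem}\label{det}
\textup{(1)} There is a generator $\omega$ of $\bigwedge^\rho M$ such that
\[ m_1\wedge\dots\wedge m_\rho\in R(a_1+\dots+a_\rho+2)\,\omega\quad\text{whenever }m_i\in M(a_i). \]

\textup{(2)} Let $a\ge0$. If a basis of $M$ lies in $M(a)$ then the matrices of $\tau,z_1,\dots,z_s$ in this basis have joint height at most $((\rho+q)a+2)\,\delta$.
\end{lem}
\begin{proof}
Let $\omega_0$ be the wedge product of a basis. Then $(q-1)\hv(\omega_0)=v(\det\Phi)$, so $\sum\hv(\omega_0)\deg v\le0$. By Lemma~\ref{approx}(3) the divisor $Z=\sum\lceil\hv(\omega_0)\rceil v$ has degree at most $\deg\Sigma\le\delta$. Hence $\deg(2D-Z)\ge g$, and there is $y\in K^\times$ with $v(y)\ge Z_v-2D_v$ for all $v$. The generator $\omega=\omega_0/y$ has $\hv(\omega)\le2D_v$, which gives (1).

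For (2) put $a'=(\rho+q)a+2$. The wedge product of the basis is $P\omega$ with $P\in K^\times\cap R(a')$. By Cramer's rule all entries of our matrices lie in $P^{-1}R(a')$. Their poles are thus bounded by the effective divisor $a'D+\operatorname{div}P$, of degree $a'\delta$.
\end{proof}

\subsection{Cartier operators}

We have $K[t]=\bigoplus_{i<q}x^i\sigma(K[t])$, and likewise for $K(t)$ and $\Ri$. Hence $V=\bigoplus_{i<q}x^i\tau(V)$. Define maps $\kappa_0,\dots,\kappa_{q-1}\colon V\to V$ by
\[ (t-\theta)^em=\sum_{i<q}x^i\tau(\kappa_im). \]
For a subset $U\subset V$ put $\kappa U=\bigcup_i\kappa_i(U)$. The maps $\kappa_i$ are $F$-linear. They preserve $M$, because $(t-\theta)^e\Phi^{-1}$ is a polynomial matrix. They also preserve each $\tau$-stable subspace $V'$, and if $U$ spans $V'$ then so does $\kappa U$. For a lattice $L$ and an integer $b$ we have
\begin{equation}\label{kl}
\kappa L\subset t^bL\iff(t-\theta)^eL\subset t^b\Ri\tau L.
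\end{equation}

\begin{lem}\label{contract}
For every $a\ge0$ we have $\kappa M(e+1+a)\subset M(e+1+a/q)$.
\end{lem}
\begin{proof}
Let $m\in M(e+1+a)$. Theorem~\ref{orth} gives
\[ q\hv(\kappa_im)\ge\hv(m)-e|v(\theta)|-(q-1)\bigl(u_v+n_v+|v(x)|\bigr). \]
For $v\in\Sigma$ the right side is at least $-(2e+q+a)D_v\ge-q(e+1+a/q)D_v$. For $v\notin\Sigma$ it is at least $-(q-1)$. At such a place $\hv$ is integer-valued, so $\hv(\kappa_im)\ge0$.
\end{proof}

For $y$ in an algebraic closure $\overline K$ let $M_y=M\otimes_{K[t]}\overline K$ be the fibre at $t=y$.

\begin{lem}\label{fibres}
Let $U\subset M$ and $y\in\overline K$, and suppose that $y^q\ne\theta$.

\textup{(1)} If $U$ spans $M_y$ then $\tau U$ spans $M_{y^q}$.

\textup{(2)} If $U$ spans $M_{y^q}$ then $\kappa U$ spans $M_y$.

\textup{(3)} If $y$ is algebraic over $\Fq$ then $M(e+2)$ spans $M_y$.
\end{lem}
\begin{proof}
The map $\tau$ induces a semilinear map $M_y\to M_{y^q}$ with the invertible matrix $\Phi(y^q)$. This gives (1). In (2), the definition of $\kappa$ shows that $\tau\kappa U$ spans $M_{y^q}$, so $\kappa U$ spans $M_y$. For (3) take a basis $U$ of $M$ inside some $M(a)$. As $\theta$ is transcendental, (2) shows that $\kappa^jU$ spans $M_y$ for all $j$. By Lemma~\ref{contract} this set lies in $M(e+2)$ for large $j$.
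\end{proof}

\subsection{A lattice at infinity}

From now on $M$ is semisimple of weight at most $w$. Until \S\ref{drinfeld} a \emph{constant} is a positive integer bounded by an effective polynomial in $r,w,\iota$ with coefficients depending only on $A$ and $t$.

\begin{lem}\label{lattice}
There are a constant $c_0$ and a lattice $L$ such that:

\textup{(1)} the sets $\tau L$, $\kappa L$ and $z_jL$ lie in $t^{c_0}L$;

\textup{(2)} $L$ is generated over $\Ri$ by elements of $\Fq(t)\cdot M(e+2)$;

\textup{(3)} $\cM\cong\bigoplus\cO(\nu_i)$ with $0\le\nu_i\le\rho c_0$.
\end{lem}
\begin{proof}
Let $\cO_\infty\subset F$ be the valuation ring of $\infty$. It is finite over $\Fq(t)\cap\Ri$. Choose $c_0\ge\rho^2w$ so that all $z_j$ lie in $t^{c_0}\cO_\infty$. Take a lattice $L^0$ with $\tau L^0\subset t^wL^0$. Replacing it by $\cO_\infty L^0$ we make it $\cO_\infty$-stable. Cramer's rule and \eqref{kl} give $\kappa L^0\subset t^{\rho w}L^0$.

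Write $V=\bigoplus V_i$ with $V_i$ minimal stable subspaces. Apply a high power of $\kappa$ to a finite spanning set of $V_i$ lying in some $M(a)$. This gives a finite spanning set of $V_i$ in $M(e+2)$. Let $\Gamma_i$ be its closure under multiplication by $\cO_\infty$ and under the maps $t^{-\rho w}\kappa_j$. Then $\Gamma_i$ lies in $V_i$, in $\Fq(t)\cdot M(e+2)$, and in $t^bL^0$ for some $b$. So $L_i=\Ri\Gamma_i$ is an $\cO_\infty$-stable lattice in $V_i$, and $(t-\theta)^eL_i\subset t^{\rho w}\Ri\tau L_i$. These properties persist when $L_i$ is multiplied by a power of $t$.

Put $L=\bigoplus L_i$. It satisfies (2), and $\kappa L\subset t^{\rho w}L$ by \eqref{kl}. The matrix $(t-\theta)^e\Phi_L^{-1}$ has entries of degree $\le\rho w$ and determinant of degree $(\rho-1)e\ge0$. Inverting it shows that the entries of $\Phi_L$ have degree at most $e+(\rho-1)\rho w\le c_0$. This proves (1).

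Let $M_i$ be the image of $M\cap(V_1\oplus\dots\oplus V_i)$ in $V_i$. Vector bundles on $\mathbf P^1_K$ split, so $M_i$ has a basis $(m_j)$ such that $(t^{\mu_j}m_j)$ is a basis of $L_i$, with $\mu_1\ge\mu_2\ge\cdots$. By (1), the coefficient of $m_l$ in the image of $m_j$ under any of $\tau,z_1,\dots,z_s$ is a polynomial of degree at most $c_0+\mu_l-\mu_j$. If $\mu_j-\mu_{j+1}>c_0$ then $m_1,\dots,m_j$ span a proper stable subspace of $V_i$, which is impossible. After multiplying $L_i$ by a power of $t$ we thus have $0\le\mu_j\le\rho c_0$. Now $\cM$ is an iterated extension of line bundles with degrees in this range. Hence $H^1(\cM(-1))=0$ and $H^0(\cM(-\rho c_0-1))=0$, which is (3).
\end{proof}

\subsection{Generation by small vectors}

We use the lattice of Lemma~\ref{lattice}. Note that if $W_b(a)$ generates $\cM(b)$ at a point, then $W_{b'}(a')$ generates $\cM(b')$ there for all $b'\ge b$ and $a'\ge a$.

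\begin{thm}\label{generate}
Let $a\ge e+2$ and $b$ be integers such that $W_b(a)$ spans $V$ over $K(t)$. Put $\nu=\deg\cM(b)$ and $N=\iota(\nu+1)$. Then $\cM(b+c_0N)$ is generated by $W_{b+c_0N}\bigl(q\rho N(a+2)\bigr)$.
\end{thm}
\begin{proof}
Choose a basis $U=\{m_1,\dots,m_\rho\}\subset W_b(a)$ of $V$, and write $m_1\wedge\dots\wedge m_\rho=P\omega$. This is a nonzero section of $\det\cM(b)\cong\cO(\nu)$, so $0\le\deg P\le\nu$. The set $U$ spans $M_y$ whenever $P(y)\ne0$. For $m\in M(a)$, Cramer's rule and Lemma~\ref{det}(1) give
\begin{equation}\label{cramer}
Pm=\sum\alpha_im_i,\qquad\alpha_i\in R(\rho a+2).
\end{equation}
We check generation at each point $y\in\overline K\cup\{\infty\}$. In each of the four cases the degree and size that we obtain are within the stated bounds.

\smallskip
\emph{Case 1: $y$ is transcendental over $\Fq$, and $y^{q^i}\ne\theta$ for all $i\ge1$.}
The elements $y^{q^j}$ are distinct, so $P(y^{q^j})\ne0$ for some $j$ with $0\le j\le\nu$. By Lemma~\ref{fibres}(2) the set $\kappa^jU$ spans $M_y$. By Lemmas~\ref{contract} and~\ref{lattice}(1) it lies in $W_{b+c_0j}(a)$.

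\smallskip
\emph{Case 2: $y=\theta^{1/q^i}$ with $i\ge1$.}
Let $j\ge0$ be least with $q^j>\iota\nu$. Then $j\le N$ and $q^j\le qN$. As $x$ is not a $p$-th power, $y^{1/q^j}$ has degree at least $q^j/\iota>\nu$ over $K$. So it is not a root of $P$. By Lemma~\ref{fibres}(1) the set $\tau^jU$ spans $M_y$. It lies in $W_{b+c_0j}(q^ja)$.

\smallskip
\emph{Case 3: $y$ is algebraic over $\Fq$.}
Write $P=P_1P_2$, where $P_1\in k[t]$ is monic and $P_2$ has no roots algebraic over $\Fq$. Given $m\in M(a)$, divide in \eqref{cramer} with remainder: $\alpha_i=\beta_iP_1+\alpha_i'$ with $\deg\alpha'_i<\deg P_1$. Since $P_1$ has coefficients in $k$, we have $\alpha_i'\in R(\rho a+2)$. Put
\[ m'=P_2m-\sum\beta_im_i=P_1^{-1}\sum\alpha_i'm_i. \]
The first expression shows that $m'\in M$. The second shows that $m'\in W_b((\rho+1)a+2)$, because $v(P_1)=0$ for all $v$. As $P_2(y)\ne0$, the image of $m$ in $M_y$ lies in the span of $m'$ and $U$. By Lemma~\ref{fibres}(3) we conclude that $W_b((\rho+1)a+2)$ spans $M_y$.

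\smallskip
\emph{Case 4: $y=\infty$.}
By Lemma~\ref{lattice}(2) the lattice $t^bL$ is generated by vectors $m\in\Fq(t)\cdot M(a)$. For such a vector, \eqref{cramer} holds with $\alpha_i\in\Fq(t)\cdot R(\rho a+2)$. Let $\alpha_i'$ be the polynomial part of the expansion of $\alpha_i$ in powers of $1/t$. Its coefficients are $\Fq$-linear combinations of coefficients of an element of $R(\rho a+2)$, so $\alpha_i'\in R(\rho a+2)$. The vector $m'=\sum\alpha_i'm_i$ lies in $M((\rho+1)a+2)$, and $m'\equiv Pm$ modulo $t^{b-1}L$. By Nakayama's lemma these vectors generate $t^{b+\deg P}L$. So $W_{b+\deg P}((\rho+1)a+2)$ generates $\cM(b+\deg P)$ at $\infty$.
\end{proof}

\subsection{Lowering the degree}

The next lemma holds for an arbitrary lattice.

\begin{lem}\label{lower}
Let $a\ge0$ and $b$ be integers such that $W_b(a)$ generates $\cM(b)$. Put $\nu=\deg\cM(b)$. Then $W_j$ is spanned by $W_j\bigl(4\rho(\nu+1)(a+2)\bigr)$ for every $j\le b$.
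\end{lem}
\begin{proof}
Finitely many elements of $W_b(a)$ define a surjection $\cO^n\to\cM(b)$. Its kernel is a sum of line bundles whose degrees are nonpositive and add up to $-\nu$. So the kernel has no $H^1$ after twisting by $\nu$. Hence for $B=b+\nu$ the space $W_B$ is spanned by the sets $t^lW_b(a)$ with $0\le l\le\nu$, and therefore by $W_B(a)$. Its dimension is $\nu+\rho(\nu+1)\le2\rho(\nu+1)$. Now
\[ t^{B-j}W_j=W_B\cap t^{B-j}W_B, \]
and multiplication by $t$ preserves every $\hv$. Apply Lemma~\ref{siegel}.
\end{proof}

\section{Applications}

\subsection{The Szpiro inequality}

\begin{thm}\label{main}
Let $L$ be the lattice of Lemma~\ref{lattice}. There are a constant $c_2$ and a basis $m_1,\dots,m_\rho$ of $M$ in $W_0(c_2)$ such that $(t^{\nu_i}m_i)$ is a basis of $L$.
\end{thm}
\begin{proof}
Let $H\ge0$ be the least integer such that $W_0(H)$ spans $W_0$. The bundle $\cM$ is globally generated, so $W_0(H)$ spans $V$. For $n\ge1$ the set $\kappa^nW_0(H)$ also spans $V$. By Lemmas~\ref{contract} and~\ref{lattice}(1) it lies in $W_b(a)$, where
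\[ b=c_0n,\qquad a=e+2+\lfloor H/q^n\rfloor. \]
We have $\deg\cM(b)\le\rho^2c_0+\rho c_0n$. By Theorem~\ref{generate} the bundle $\cM(b')$ is generated by $W_{b'}(a')$ for some integers $0\le b'\le cn$ and $0\le a'\le cn(a+2)$, with $c$ a constant. Lemma~\ref{lower} then gives a constant $c_1$, independent of $n$, such that
\begin{equation}\label{descent}
W_j\text{ is spanned by }W_j\bigl(c_1n^2(e+4+\lfloor H/q^n\rfloor)\bigr)\quad\text{for all }j\le0.
\end{equation}

Take $n=\max\{10,2c_1\}$, so that $q^n\ge n^3\ge2c_1n^2$. By the minimality of $H$, the case $j=0$ gives $H\le c_1n^2(e+4)+H/2$. Thus $H\le c_2$ for the constant $c_2=2c_1n^2(e+4)$. Substituting this in \eqref{descent} we see that $W_j(c_2)$ spans $W_j$ for all $j\le0$.

The graded module $\bigoplus_jW_j$ is free over the homogeneous coordinate ring of $\mathbf P^1_K$, with generators in the degrees $-\nu_i\le0$. So the sets $W_j(c_2)$ with $j\le0$ generate it. A minimal generating subset is a homogeneous basis, and this is the required basis of $M$.
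\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Use the basis of Theorem~\ref{main}. By Lemma~\ref{lattice} the matrices of $\tau,z_1,\dots,z_s$ have entries of degree at most $(\rho+1)c_0$. Their height is bounded by Lemma~\ref{det}(2) and \eqref{delta}.
\end{proof}

\begin{rmk}\label{oneprime}
At each place we used only one sequence of admissible polynomials of unbounded degree. So Theorems~\ref{A} and~\ref{B} remain true if $\ff_v$ is computed from the Tate module at a single admissible prime, which may depend on $v$. In particular they hold with $u_v$ replaced by the Swan conductor of \cite{AH}, which is at least as large as the highest break at that prime.
\end{rmk}

\subsection{Drinfeld modules}\label{drinfeld}

In this subsection constants are effective functions of $A,t,r,\iota$, not necessarily polynomial.

\begin{proof}[Proof of Theorem~\ref{A}]
We use the notation of Example~\ref{drin}. Take the basis $(m_i)$ of Theorem~\ref{main}, and let $m$ be a member with the largest degree $n$ in $\tau$. The vectors $m,\dots,\tau^{\rho-1}m$ generate $\Lambda_{n+\rho-1}$ and lie in $t^{\rho c_0}L$. Hence
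\[ n+\rho=\dim(M\cap\Lambda_{n+\rho-1})\le\dim W_{\rho c_0}, \]
so $n$ is bounded by a constant.

Choose $0\le j<\rho$ and $b\ge0$ with $n+j+\rho-1=\rho b$. The vectors $m_i$ generate $M$, and the vectors $\tau^jm,\dots,\tau^{j+\rho-1}m$ generate $\Lambda_{\rho b}=t^b\Lambda_0$. All of them lie in $t^b\Lambda_0\cap M(q^{2\rho}c_2)$. The bundle defined by $\Lambda_0$ is $\cO\oplus\cO(-1)^{\rho-1}$, and its space of sections is $K\subset K[\tau]$. Lemma~\ref{lower} for this lattice gives a constant $c_3$ and an element $y\in K^\times$ which lies in $M(c_3)$.

Put $\varphi'=y\varphi y^{-1}$ and write $\varphi'_t=\theta+g_1\tau+\dots+g_\rho\tau^\rho$. The basis $y,\tau y,\dots,\tau^{\rho-1}y$ of $M$ lies in $M(q^\rho c_3)$. In this basis the matrix of $\tau$ has the last row
\[ g_\rho^{-1}\,(t-\theta,\,-g_1,\,\dots,\,-g_{\rho-1}), \]
and its other entries are $0$ or $1$. By the product formula its height equals $h(\varphi'_t)$. Lemma~\ref{det}(2) and \eqref{delta} finish the proof.
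\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem~\ref{C}]
By Theorem~\ref{B} each of our motives is described by at most $(s+1)\rho^2(c+1)$ elements of $K$ of height at most $X=c(N+g+d)$. These elements can be listed. By the Weil bound the class number of $K$ is at most $(1+\sqrt{|k|})^{2g}\le|k|^{3g}$. So there are at most $|k|^{3g+j+1}$ effective divisors of degree $j$, and each has at most $|k|^{j+1}$ sections. Hence $K$ has $|k|^{O(X+g)}$ elements of height at most $X$, and the bound follows.
\end{proof}

\subsection{The hypotheses}

The following examples, with $A=\Fq[t]$ and $K=\Fq(x)$, show the role of each assumption.

\begin{ex}
For nonconstant $a\in\Fq[x]$ consider $\varphi_t=x^{q^n}+a^{q^n}\tau+\tau^2$. The torsion fields, and hence the conductor, do not depend on $n$. Here $d=\iota=q^n$, and the $j$-invariant has height $q^n(q+1)\deg a$. Letting first $n$ and then $\deg a$ grow shows that the constant must depend on $\iota$. The modules $a^{q^n}\tau+\tau^2$ show in the same way that Theorem~\ref{A} fails in special characteristic.
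\end{ex}

\begin{ex}
Take $\theta=x$. For nonconstant $a\in\Fq[t]$ consider the motives with matrices
\[ \begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad\begin{pmatrix}0&1\\-1&a\end{pmatrix}. \]
Their conductors are zero. Comparing degrees in $x$ shows that their stable lines, and the isomorphisms between them, are defined over $\Fq(t)$. So each family contains infinitely many isomorphism classes. The first has weight at most $1$ and is not semisimple. The second consists of simple motives of unbounded weight. Thus Theorem~\ref{C} needs both semisimplicity and the bound on the weight.
\end{ex}

\end{document}
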